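\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage]{hyperref}

\def\Ric{\mathrm{Ric}}
\def\Area{\mathrm{Area}}
\def\Div{\operatorname{div}}
\def\supp{\operatorname{supp}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\RR{\mathbb{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title[Compactness under a scalar curvature lower bound]{Compactness of noncollapsed $3$-manifolds with scalar curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a compactness theorem for closed oriented $3$-manifolds $(M_i,g_i)$ in which the only curvature hypothesis is a lower bound on the scalar curvature. Suppose that the volumes, the isoperimetric constants and the least areas of nonseparating surfaces are uniformly controlled. Then for every $\varepsilon>0$ one can delete open sets $Z_i$, of volume and boundary area at most $\varepsilon$, so that a subsequence of $M_i\setminus Z_i$ converges in the measured Gromov-Hausdorff sense and in the volume preserving intrinsic flat sense. The limit is a rectifiable geodesic space with its Hausdorff measure, and its tangent cones are Euclidean almost everywhere. The main step is a uniform atlas of harmonic coordinates, with $W^{1,2}$ bounds on the metric, covering all but a small volume.

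\medskip

\noindent\textsc{R\'esum\'e.}
Nous d\'emontrons un th\'eor\`eme de compacit\'e pour les vari\'et\'es ferm\'ees non effondr\'ees de dimension trois \`a courbure scalaire minor\'ee. Apr\`es excision d'ouverts dont le volume et l'aire du bord sont petits, une sous-suite converge, sans perte de volume, vers un espace g\'eod\'esique rectifiable dont les c\^ones tangents sont presque partout euclidiens.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $|E|$ for the volume and $P(E)$ for the perimeter of a set $E$. A closed connected oriented Riemannian $3$-manifold $(M,g)$ is called \emph{$K$-noncollapsed}, for a given $K\geq1$, if
\begin{itemize}
\item[(N1)] $K^{-1}\leq |M|\leq K$;
\item[(N2)] $\min\{|E|,|M\setminus E|\}^{2/3}\leq K\,P(E)$ for every $E\subset M$;
\item[(N3)] every closed connected embedded two-sided surface which does not separate $M$ has area at least $K^{-1}$.
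\end{itemize}
Let $\mathrm{MinA}(M)$ be the infimum of the areas of closed embedded minimal surfaces. Condition (N3) is empty when $b_1(M)=0$, and it holds whenever $\mathrm{MinA}(M)\geq K^{-1}$. We denote by $\cM(K)$ the class of $K$-noncollapsed manifolds with scalar curvature $R_g\geq-K$.

For the Ricci curvature, the work of Gromov, Colding \cite{Col97} and Cheeger-Colding \cite{CC} gives the following compactness theorem.

\begin{thm}\label{ricci}
A sequence of $K$-noncollapsed manifolds with $\Ric\geq-K$ has a subsequence converging in the measured Gromov-Hausdorff sense to a rectifiable space $(X,d,\cH^3)$ whose tangent cones are Euclidean almost everywhere.
\end{thm}

\begin{ques}\label{question}
How much of this theorem survives when only the scalar curvature is bounded from below?
\end{ques}

Following suggestions of Gromov \cite{Gro14}, Sormani \cite{Sor23} formulated a conjecture in terms of the intrinsic flat distance of \cite{SW11}.

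\begin{conj}\label{GS}
Let $M_i$ be closed oriented $3$-manifolds with $R\geq0$, with volume and diameter uniformly bounded from above, and with $\mathrm{MinA}$ uniformly bounded from below. Then a subsequence converges in the volume preserving intrinsic flat sense to a connected geodesic rectifiable space, which has Euclidean tangent cones almost everywhere and nonnegative scalar curvature in a generalized sense.
\end{conj}

\begin{rmk}
Intrinsic flat limits exist without any curvature hypothesis \cite{Wen11}. The difficulty is to show that no volume is lost and that the limit is infinitesimally Euclidean.
\end{rmk}

Park-Tian-Wang \cite{PTW18} studied rotationally symmetric metrics, and Tian-Wang \cite{TW24} studied warped products. Lee-Naber-Neumayer \cite{LNN23} obtained rectifiable limits in their $d_p$ topology when the entropy is almost Euclidean. Kazaras-Xu \cite{KX23} showed that in dimension three a closed curve can be shrunk almost to a point by changing the metric in a thin tube, with an arbitrarily small loss of scalar curvature. So one should not expect to control the distance function on all of $M_i$.

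For the stability of the positive mass theorem, Huisken-Ilmanen \cite{HI01} had proposed to delete a set of small boundary area. Kazaras-Khuri-Lee \cite{KKL21} proved stability under a Ricci lower bound, using the mass inequality of \cite{BKKS22}. Dong \cite{Don24} showed, without a Ricci bound, that a uniformly asymptotically flat $3$-manifold of small mass has almost isometric harmonic coordinates outside a set of small boundary area. Dong-Song \cite{DS25} then proved the Huisken-Ilmanen conjecture, and Wang-Zhang \cite{WZ26} recently extended their theorem to all dimensions. See \cite{ABK22, BX26} and the survey \cite{Sor26} for related results.

These stability theorems concern sequences which nearly attain equality in a rigidity theorem, so that the limit is known in advance. Our main result answers Question \ref{question} for arbitrary sequences in $\cM(K)$: after an excision of the kind proposed by Huisken-Ilmanen, all the conclusions of Theorem \ref{ricci} hold.

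\begin{thm}\label{main}
Let $(M_i,g_i)\in\cM(K)$ and $\varepsilon>0$. There are open sets $Z_i\subset M_i$ with smooth boundary and connected complement, satisfying
$$
\Area(\partial Z_i)+|Z_i|\leq\varepsilon,
$$
with the following property. Let $\hat d_i$ be the length metric of $M_i\setminus Z_i$. Up to a subsequence,
$$
(M_i\setminus Z_i,\hat d_i,\mathrm{vol}_{g_i})\to(X,d,\cH^3)
$$
in the measured Gromov-Hausdorff sense, where $X$ is a compact geodesic space. The subsequence also converges to $X$ in the volume preserving intrinsic flat sense. The space $X$ is countably $\cH^3$-rectifiable, and at $\cH^3$-almost every point its tangent cone is unique and isometric to $(\RR^3,g_E)$.
\end{thm}

To our knowledge, no such result was known without symmetry, a further curvature bound, or a smallness hypothesis.

\begin{rmk}
Theorem \ref{main} is a version of Conjecture \ref{GS}, not the conjecture as stated. We assume an isoperimetric inequality and a lower volume bound. We delete a set whose boundary area is arbitrarily small but need not tend to zero with $i$. We do not prove a generalized scalar curvature bound on $X$. On the other hand, the lower bound on $R_g$ may be negative, and small separating minimal surfaces are allowed. Condition (N3) rules out connected sums of many small spheres along an expander graph, which can satisfy $R>0$, (N1) and (N2) while shrinking to a point.
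\end{rmk}

The theorem follows from a uniform estimate on each member of $\cM(K)$. For $f=(f^1,\dots,f^k)$, let $Q_f=(\langle\nabla f^a,\nabla f^b\rangle)$ be the Gram matrix.

\begin{defn}
Let $0\leq k\leq3$. A \emph{$k$-patch of size $L$} is a pair $(\phi,f)$, where $\phi:M\to[0,1]$ is Lipschitz and $f$ is a harmonic map from a neighborhood of $\supp\phi$ to $\RR^k$, such that
$$
|f|\leq L\ \text{ and }\ L^{-1}I\leq Q_f\leq LI\ \text{ on }\supp\phi,\qquad \int_{\supp\phi}\big(|\nabla\phi|^2+|\nabla^2f|^2\big)\leq L.
$$
Its \emph{core} is $\{\phi=1\}$. A \emph{chart} is a $3$-patch for which $f$ is injective and orientation preserving on $\{\phi>0\}$.
\end{defn}

In a chart, $Q_f$ is the inverse of the coefficient matrix of $g$. So the metric is uniformly elliptic and bounded in $W^{1,2}$. The cutoff $\phi$ allows the domain of the chart to have holes, but only of bounded capacity.

\begin{thm}\label{atlas}
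For every $K$ and $\varepsilon>0$ there is $L=L(K,\varepsilon)$ such that every $(M,g)\in\cM(K)$ is covered, up to a set of volume $\varepsilon$, by the cores of at most $L$ charts of size $L$.
\end{thm}

\begin{rmk}
Integration by parts in a chart gives $\int\phi R_g\leq C(L)$. Thus the lower bound on $R_g$ forces a uniform $L^1$ bound on $R_g$ outside a set of volume $\varepsilon$.
\end{rmk}

\begin{rmk}
Consider the one-ended $(A,B,\sigma)$-asymptotically flat manifolds of \cite{Don24} with $R_g\geq0$, $H_2(M,\mathbb Z)=0$, and $|E|^{2/3}\leq KP(E)$ for bounded $E$. Cut along a large coordinate sphere, make the metric a product near the cut, and double. By the trace inequality on the collar, the result lies in $\cM(K')$ with $K'=K'(A,B,\sigma,K)$. Both theorems apply to it, whatever the mass is.
\end{rmk}

We now describe the proof. In \cite{Don24, DS25}, the end of the manifold supplies three harmonic functions. The mass bounds their Hessians, their gradients are independent at infinity, and the resulting map has degree one. Each of these three facts needs a substitute here.

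The Hessian bound is obtained in Section \ref{green}. Munteanu-Wang \cite{MW23} and Agostiniani-Mazzieri-Oronzio \cite{AMO24} showed that Stern's formula \cite{Ste22} gives a differential inequality for $\int_{\{G=s\}}|\nabla G|^2$, where $G$ is a Green's function. To get an upper bound from it, one needs information far from the pole, which they take from infinity. We take it from a free boundary. Around each point we find a domain on whose boundary $|\nabla G|^2$ is a fixed multiple of the mean curvature, and this gives the sharp bound $\int_{\{G=s\}}|\nabla G|^2\leq4\pi s^2$.

For independence, we show in the same section that $\nabla G$ cannot lie almost in the span of two almost parallel vector fields. If it did, $G$ would satisfy the Bochner inequality of a harmonic function on the plane, which is incompatible with the sharp bound. Any vector field with a $W^{1,2}$ bound is almost parallel at small scales around most points. So in Section \ref{coordinates} we can add Green's functions at smaller and smaller scales, until three independent gradients are available on most of $M$.

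For injectivity, we compose an almost extremal function for the Euclidean Sobolev inequality with $1/G$ and push it forward to $\RR^3$. If the harmonic map had several sheets nearly everywhere, the result would beat the best Sobolev constant.

In Section \ref{convergence} we use the co-area formula, as in \cite{Don24, DS25}, to delete a set of small boundary area outside of which the metric is H\"older continuous in the charts. We then pass to the limit.

\subsection*{Notations}
The letters $C$ and $c$ denote positive constants which depend only on $K$, unless other dependence is displayed. We write $\Psi(r|L)$ for a quantity which tends to $0$ with $r$ when $K$ and $L$ are fixed. A quotient by $|\nabla u|$ is taken to be zero at critical points of $u$. Balls for the length metric of a subdomain are denoted by $\hat B(x,r)$. We use the cutoff $\beta(t)=\min\{1,(2t-1)_+\}$, which vanishes for $t\leq\frac12$ and equals $1$ for $1\leq t\leq\infty$.

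\section{Preliminaries}

Throughout the paper $(M,g)\in\cM(K)$.

\subsection{Level sets of harmonic functions}
Let $u$ be a harmonic function on an open subset of $M$, which is proper as a map to an open interval. For a regular value $s$ put $\Sigma_s=\{u=s\}$, $\nu=\nabla u/|\nabla u|$, and
$$
\cA(s)=\int_{\Sigma_s}|\nabla u|^2,\qquad \cE(s)=\int_{\Sigma_s}\frac{|\nabla^2u|^2}{|\nabla u|^2}.
$$
We use Stern's formula \cite{Ste22} in the following form; compare \cite{MW23, AMO24}.

\begin{lem}\label{stern}
The function $\cA$ has a locally absolutely continuous representative. Almost everywhere $\cA'=\int_{\Sigma_s}\nabla^2u(\nu,\nu)$ and $(\cA')^2\leq\frac23\cA\cE$. In the sense of distributions,
$$
\cA''\geq\frac12\cE+\frac12\int_{\Sigma_s}R_g-2\pi\chi(\Sigma_s).
$$
\end{lem}
\begin{proof}
Let $\eta\geq0$ be a test function on the interval. Since $u$ is harmonic,
$$
\int\eta'(u)|\nabla u|^3=-\int\eta(u)\langle\nabla|\nabla u|,\nabla u\rangle .
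$$
By the co-area formula this is the formula for $\cA'$. The bound on $(\cA')^2$ follows from $|\nabla^2u|^2\geq\frac32\nabla^2u(\nu,\nu)^2$.

Next, integrate the Bochner formula for $(|\nabla u|^2+\kappa)^{1/2}$ against $\eta(u)$ and let $\kappa\to0$. By Fatou's lemma,
$$
\int\eta''(u)|\nabla u|^3\geq\int\eta(u)\,\frac{|\nabla^2u|^2-|\nabla|\nabla u||^2+\Ric(\nabla u,\nabla u)}{|\nabla u|}.
$$
On a regular level set, the Gauss equation shows that the numerator equals $\frac12|\nabla^2u|^2+\frac12|\nabla u|^2(R_g-R_{\Sigma_s})$. Now apply the co-area formula and the Gauss-Bonnet theorem.
\end{proof}

\subsection{Consequences of the isoperimetric inequality}
Conditions (N1) and (N2) imply the Sobolev inequalities
\begin{equation}\label{sob}
\|f\|_6\leq C\|\nabla f\|_2\ \text{ if }|\{f\neq0\}|\leq\tfrac12|M|,\qquad \|f\|_6\leq C\|f\|_{W^{1,2}}\ \text{ in general}.
\end{equation}
Hence the heat kernel satisfies $e^{-t}h_t(p,x)\leq Ct^{-3/2}$ for all $t>0$ \cite[Theorem 2.4.2]{Dav89}. Set
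$$
\Gamma(p,x)=4\pi\int_0^\infty e^{-t}h_t(p,x)\,dt,\qquad \cB(p,r)=\{x:\Gamma(p,x)>1/r\},
$$
so that $(1-\Delta)\Gamma(p,\cdot)=4\pi\delta_p$. The sets $\cB(p,r)$ take the place of geodesic balls until Section \ref{convergence}.

\begin{lem}\label{balls}
For all $p$ and $r>0$ we have $|\cB(p,r)|\leq Cr^3$. In particular $\|\Gamma(p,\cdot)\|_2\leq C$. For $e\geq0$ and $f\in W^{1,2}(M)$,
\begin{align}
\int_M\int_{\cB(p,r)}e(x)\,dx\,dp&\leq Cr^3\int_Me,\label{fubini}\\
\int_M\int_{\cB(p,r)}|f(x)-f(p)|^2\,dx\,dp&\leq Cr^5\int_M|\nabla f|^2.\label{poincare}
\end{align}
\end{lem}
\begin{proof}
For a suitable $C_1$, the times $t\geq C_1r^2$ contribute at most $1/(2r)$ to $\Gamma$. Therefore
$$
1_{\cB(p,r)}(x)\leq8\pi r\int_0^{C_1r^2}h_t(p,x)\,dt .
$$
Integrating in $x$ gives the volume bound, and integrating in $p$ gives (\ref{fubini}). For (\ref{poincare}), use $\iint|f(x)-f(p)|^2h_t=2\int f(f-e^{t\Delta}f)\leq2t\int|\nabla f|^2$.
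\end{proof}

\subsection{Limit spaces}
We use the metric currents of Ambrosio-Kirchheim \cite{AK00}. For an integral $3$-current $T$, let $\mathrm{set}(T)$ be the set where its mass measure $\|T\|$ has positive lower $3$-density. Intrinsic flat convergence is called volume preserving if the masses converge.

\begin{thm}[{\cite{AK00}, \cite[Theorem 3.20]{SW11}}]\label{SW}
Let $N_i$ be compact oriented Riemannian $3$-manifolds with boundary, with uniformly bounded volumes and boundary areas. Suppose that they are embedded in a compact metric space by distance preserving maps, and converge there to $X$ in the Hausdorff sense. Then, up to a subsequence, their currents converge weakly to an integral current $T$ supported in $X$, and $N_i$ converges to $(\mathrm{set}(T),d,T)$ in the intrinsic flat sense.
\end{thm}

\begin{thm}[\cite{Kir94}]\label{kirchheim}
If $X$ is countably $\cH^3$-rectifiable and $\cH^3(X)<\infty$, then $\cH^3(B(x,t))/\frac{4\pi}3t^3\to1$ as $t\to0$ for $\cH^3$-almost every $x$.
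\end{thm}

\section{Effective estimates on local Green's functions}\label{green}

We first choose a domain around each point. The mean curvature $H$ is taken with respect to the outward normal, so that it is positive for a Euclidean ball.

\begin{lem}\label{free}
There is $\lambda=\lambda(K)>0$ such that every $p\in M$ lies in a smooth connected domain $D$, with connected complement and $|D|\leq\frac12|M|$, for which the solution of $-\Delta u=4\pi\delta_p$, $u|_{\partial D}=0$ satisfies
$$
u\leq\Gamma(p,\cdot)+C\ \text{ in }D,\qquad |\nabla u|^2=\lambda H\ \text{ on }\partial D.
$$
\end{lem}
\begin{proof}
\textbf{Step 1): a variational problem.} Write $\Gamma=\Gamma(p,\cdot)$. For large $\lambda$ we minimize
$$
J(v,D)=\int_M(|\nabla v|^2+2\Gamma v)+\lambda P(D)
$$
over pairs with $v\in W^{1,2}(M)$, $|D|\leq\frac12|M|$ and $v=\Gamma$ almost everywhere outside $D$. The negative part of $v$ vanishes outside $D$. So (\ref{sob}) gives
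$$
J\geq\tfrac12\|\nabla v\|_2^2-C+\lambda P(D).
$$
Since $\int_{M\setminus D}|v|\leq4\pi$, minimizing sequences are bounded in $W^{1,2}\times BV$.

Testing the equation of $\Gamma$ with $v_s=\min\{\Gamma,s\}$ gives $\int(|\nabla v_s|^2+\Gamma v_s)=4\pi s$. By Lemma \ref{balls} and the co-area formula, $\int_S^{2S}P(\{\Gamma>s\})\,ds\leq C/S$. For $S=\lambda^{1/3}$, one of the pairs $(v_s,\{\Gamma>s\})$ therefore has $J\leq C\lambda^{1/3}$. So a minimizer $(v,D)$ exists, and $P(D)\leq C\lambda^{-2/3}$. We fix $\lambda$ so large that
\begin{equation}\label{small}
|D|\leq(KP(D))^{3/2}\leq\tfrac1{10}|M|.
\end{equation}
Enlarging $D$ keeps $v$ admissible, so
\begin{equation}\label{outward}
P(D)\leq P(D')\quad\text{if }D'\supset D\text{ and }|D'|\leq\tfrac12|M|.
\end{equation}
Put $u=\Gamma-v$. Under variations supported away from $p$, the functional $J$ changes by the same amount as $\int|\nabla u|^2+\lambda P(D)$.

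\textbf{Step 2): regularity.} We follow the argument of De Philippis-Velichkov \cite{DPV14}. This step is qualitative, and the constants $C_M$, $c_M$ may depend on $(M,g)$ and $p$.

Comparing $D$ with $D\cup B(x,r)$ in (\ref{outward}) gives the usual density estimate: $|B(x,r)\setminus D|\geq c_Mr^3$ for small $r$ and all $x$ in the support of $1_{M\setminus D}$. So, after changing a null set, $D$ is the open complement of this support. Since $v\in L^6$, the density estimate also shows that $p\in D$. In $D$ we have $\Delta v=\Gamma$, that is, $-\Delta u=4\pi\delta_p$. Comparison with $u_+$ and with $(u-t\varphi)_+$, $\varphi\geq0$, shows that $u$ is nonnegative and subharmonic on $M\setminus\{p\}$. By the weak Harnack inequality and the density estimate, $u$ tends to zero at $\partial D$.

Let $d$ be the distance to $M\setminus D$. We claim that $\Delta d\leq C_M$ in the viscosity sense where $d$ is positive and small. Suppose a smooth $\varphi\leq d$ touches $d$ at $x_0$. Let $y_0\in\partial D$ be a nearest point, let $\ell=d(x_0)$, and let $\Pi$ be the parallel transport along the geodesic from $y_0$ to $x_0$. Since $\varphi\leq\mathrm{dist}(\cdot,y_0)$, the gradient of $\varphi$ at $x_0$ is the unit tangent $n$ of this geodesic, and $\nabla^2\varphi(n,n)\leq0$. For small $V$, the second variation formula gives $\mathrm{dist}(\exp_{y_0}V,\exp_{x_0}\Pi V)\leq\ell+C_M|V|^2$. Hence, near $y_0$, the set
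$$
\{\exp_{y_0}V:\ \varphi(\exp_{x_0}\Pi V)>\ell+C_M|V|^2\}
$$
is contained in $D$ and has a smooth boundary through $y_0$. Its mean curvature at $y_0$ is nonnegative. Otherwise we could push it slightly outward near $y_0$ and add it to $D$, contradicting (\ref{outward}). This bounds the trace of $\nabla^2\varphi$ on $n^\perp$ and proves the claim.

Thus $d-C_Md^2$ is superharmonic near $\partial D$, and comparison gives $u\leq C_Md$. So $u$ is Lipschitz near $\partial D$. Cutting $u$ off to zero on a small ball $B(x,r)$, $x\in\partial D$, then costs energy at most $C_Mr^3$. Hence $P(D)\leq P(D')+C_Mr^3$ whenever $D'$ agrees with $D$ outside $B(x,r)$. In dimension three such almost minimizers have $C^{1,\alpha}$ boundary \cite{Tam82, Sim22}. Then $u$ is $C^{1,\alpha}$ up to $\partial D$, the first variation gives $\lambda H=|\nabla u|^2$, and Schauder estimates show that $\partial D$ is smooth.

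\textbf{Step 3): conclusion.} A component of $D$ not containing $p$ could be discarded, so $D$ is connected. By (N2) and (\ref{small}), the components of $M\setminus D$ of volume at most $\frac12|M|$ have total volume at most $\frac1{10}|M|$. Adding them to $D$ would contradict (\ref{outward}), so $M\setminus D$ is connected. Finally, $\Delta v=\Gamma$ in $D$, $v\geq0$ on $\partial D$ and $\|\Gamma\|_2\leq C$. The De Giorgi-Stampacchia estimate, which uses only (\ref{sob}), gives $v\geq-C$.
\end{proof}

\begin{prop}\label{G}
There are $s_0$ and $C$, depending only on $K$, with the following property. For every $p\in M$ there is a harmonic function $G=G_p$ on a punctured neighborhood of $p$, with $G(p)=+\infty$, such that for $s\geq s_0$ the set $\{G\geq s\}$ is compact, $\{G>s\}\subset\cB(p,2/s)$, and
\begin{gather}
\int_{\{G=s\}}|\nabla G|=4\pi,\qquad\int_{\{G=s\}}|\nabla G|^2\leq4\pi s^2\quad\text{for regular values }s,\label{G1}\\
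\tfrac{4\pi}3s^{-3}\leq|\{G>s\}|\leq Cs^{-3},\label{G2}\\
\int_{\{s<G<2s\}}\frac{|\nabla^2G|^2}{|\nabla G|}\leq Cs.\label{G3}
\end{gather}
\end{prop}
\begin{proof}
Let $u$ be given by Lemma \ref{free}, extended by zero. Its flux through each $\Sigma_s$ is $4\pi$, and $|\{u>s\}|\leq C\min\{1,s^{-3}\}$ by Lemma \ref{balls}. Summing the inequality $\int_{\{s<u<2s\}}|\nabla u|\leq(4\pi s|\{u>s\}|)^{1/2}$ over dyadic $s$ gives $\int_0^\infty\Area(\Sigma_s)\,ds\leq C$.

By the maximum principle and the connectedness of $M\setminus D$, both $\{u>s\}$ and $\{u<s\}$ are connected. So if a regular level set has several components, none of them separates $M$. By (N3),
$$
\chi(\Sigma_s)\leq2+2K\Area(\Sigma_s).
$$
Lemma \ref{stern} now gives, with $a(s)=C\,\Area(\Sigma_s)$,
\begin{equation}\label{ode}
\cA''\geq\tfrac12\cE-4\pi(1+a),\qquad\int_0^\infty a\leq C.
\end{equation}
Write $\cA=4\pi y^2$. Since $\cE\geq\frac32(\cA')^2/\cA$, on $\{y>0\}$ we have
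\begin{equation}\label{ode-y}
2yy''\geq(y')^2-1-a
\end{equation}
as measures. We take the right continuous representative of $y'$; it can only jump upward. At the pole $|\nabla u|/u^2\to1$, so $y(s)/s\to1$ as $s\to\infty$. By the Hopf lemma, $y$ is smooth near $s=0$.

Put $\alpha(s)=\int_s^\infty\frac{a(t)}{2(1+t)}\,d t$, so that $\alpha(0)+\int_0^\infty\alpha\leq C$. We claim that
\begin{equation}\label{slope}
y'(s)\leq1+\alpha(s)\quad\text{whenever }y(s)\geq1+s.
\end{equation}
Suppose this fails at $s_1$. As long as $y'>1$ to the right of $s_1$, we have $y\geq1+s$, and so $y'-\alpha$ is nondecreasing by (\ref{ode-y}). It follows that $y'\geq y'(s_1)-\alpha(s_1)>1$ on all of $[s_1,\infty)$. This contradicts $y/s\to1$.

Now we use the free boundary condition. By the Cauchy-Schwarz inequality,
$$
\cA'(0)=\int_{\partial D}H|\nabla u|=\frac1\lambda\int_{\partial D}|\nabla u|^3\geq\frac{\cA(0)^2}{4\pi\lambda},
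$$
that is, $y(0)^3\leq2\lambda y'(0)$. With (\ref{slope}) this gives $y(0)\leq C$. Integrating (\ref{slope}), we get $y(s)\leq s+C_0$ for all $s\geq0$, where $C_0=C_0(K)$.

Let $G=u+C_0$. Then (\ref{G1}) holds for $s>C_0$. Since $G\leq\Gamma+C$, the inclusion $\{G>s\}\subset\cB(p,2/s)$ and the upper bound in (\ref{G2}) hold for large $s$. By (\ref{G1}) and H\"older's inequality, $\int_{\{G=s\}}|\nabla G|^{-1}\geq4\pi s^{-4}$, which gives the lower bound in (\ref{G2}). For (\ref{G3}), test (\ref{ode}) with a cutoff function of the level of $G$ which equals $1$ on $[s,2s]$, is supported in $(s/2,4s)$, and has second derivative at most $Cs^{-2}$.
\end{proof}

By \emph{rescaling by $\rho$} we mean replacing $(g,G)$ with $(\rho^{-2}g,\rho G)$. After this, (\ref{G1})--(\ref{G3}) hold with the same constants for all $s\geq\rho s_0$. The next lemma is the source of independent gradients.

\begin{lem}\label{transversal}
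There is $\delta=\delta(K)\in(0,1)$ with the following property. Rescale by some $\rho\leq\delta/s_0$, and let $W=\{\delta<G<1/\delta\}$. Let $X_1,X_2$ be Lipschitz vector fields such that
$$
\langle X_1,\xi\rangle^2+\langle X_2,\xi\rangle^2\leq|\xi|^2\ \text{ for all }\xi,\qquad \int_W\big(|\nabla X_1|^2+|\nabla X_2|^2\big)\leq\delta.
$$
Then $q=|\nabla G|^2-\langle X_1,\nabla G\rangle^2-\langle X_2,\nabla G\rangle^2$ satisfies $\int_Wq\geq\delta$.
\end{lem}
\begin{proof}
Suppose there is a sequence of counterexamples with $\delta\to0$. We omit the index of the sequence. Put $T=\log(1/\delta)$, $\kappa=1/T$, $w=|\nabla G|$, and
$$
f_a=\langle X_a,\nabla G\rangle,\qquad F=(|f|^2+\kappa^2)^{1/2},\qquad n=(n_1,n_2,n_3)=\frac{(f_1,f_2,\kappa)}F .
$$
Let $\zeta$ be the function of $w$ which equals $1$ for $w\leq T$, equals $0$ for $w\geq T^2$, and is affine in $\log w$ in between. By (\ref{G1}), after passing to a subsequence, the functions $s\mapsto\int_{\{G=s\}}\zeta w^2$ converge weakly-$*$ in $L^\infty_{loc}(0,\infty)$ to a function $A$ with $0\leq A\leq4\pi s^2$. The set $\{1<G<2\}$ has bounded volume, and on it $\int\zeta w^2\geq4\pi-T^{-1}\int w^3\geq4\pi-C/T$. So H\"older's inequality gives
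\begin{equation}\label{nonzero}
\int_1^2A>0.
\end{equation}

Fix $0\leq\eta\in C_c^\infty(0,\infty)$. In integrals over $M$ we write $\eta$ for $\eta(G)$, and we integrate only over $\{G\in\supp\eta\}$. On this set the volume, $\int w^3$ and $\int|\nabla^2G|^2/w$ are bounded. There are two kinds of error terms.
\begin{itemize}
\item[(a)] Since $|\nabla\zeta|\leq|\nabla^2G|/(w\log T)$, we have $\int|\nabla\zeta|(|\nabla^2G|+w^2)=o(1)$.
\item[(b)] On $\{w\leq T^2\}$, the $L^2$ norms of $\nabla^2G$, $\nabla f$, $\nabla n$ and $\nabla\zeta$ are bounded by a power of $T$, while those of $\nabla X_a$ and $q$ are at most $T^2\delta^{1/2}$. Any power of $T$ times $\delta^{1/2}$ is $o(1)$.
\end{itemize}

\textbf{Step 1): the second derivative.} Since $G$ is harmonic, for every compactly supported Lipschitz $\varphi$,
$$
\int\langle\nabla f_a,\nabla\varphi\rangle=\int\Big((\mathcal L_{X_a}g)(\nabla G,\nabla\varphi)-\langle\nabla G,\nabla\varphi\rangle\Div X_a\Big).
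$$
To see this, integrate $X_a\langle\nabla G,\nabla\varphi\rangle$ by parts. Take $\varphi=\eta\zeta n_a$ and sum over $a=1,2$. The right side is $o(1)$ by (b). On the left we use $\sum_a\langle\nabla f_a,\nabla n_a\rangle=F|\nabla n|^2$ and $\sum_an_a\nabla f_a=\nabla F$. So
$$
\int\eta\zeta F|\nabla n|^2=-\int\langle\nabla F,\nabla(\eta\zeta)\rangle+o(1)=\int\eta''\zeta Fw^2+o(1).
$$
In the second equality we integrated by parts, and we dropped the terms containing $\nabla\zeta$ by (a) and (b). Since $w^2|F-w|\leq\kappa w^2+wq$, we conclude that
\begin{equation}\label{second}
\int\eta\zeta F|\nabla n|^2\to\int_0^\infty\eta''A.
\end{equation}

\textbf{Step 2): the first derivative.} Let $Y=n_1X_1+n_2X_2$ and $\nu=\nabla G/w$. We have $|Y|\leq1$ and $\langle Y,\nabla G\rangle=|f|^2/F\geq|f|-\kappa$. Hence $w^3|Y-\nu|^2\leq2wq+2\kappa w^2$, and the integral of this over $\{w\leq T^2\}$ is $o(1)$. Also $|\nabla(\eta\zeta w^2)|\leq C(\eta)(w^3+w|\nabla^2G|)$. By the Cauchy-Schwarz inequality and (a),
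\begin{align*}
\int\eta\zeta w^2\Div Y&=-\int\langle\nu,\nabla(\eta\zeta w^2)\rangle+o(1)\\
&=-\int\eta'\zeta w^3-2\int\eta\zeta\langle\nabla G,\nabla w\rangle+o(1)=\int\eta'\zeta w^3+o(1).
\end{align*}
The last equality uses $\int\langle\nabla G,\nabla(\eta\zeta w)\rangle=0$. By (b), we may replace $w^2$ by $|f|^2$ on the left and drop the terms $n_a\Div X_a$. So
\begin{equation}\label{first}
\int\eta\zeta|f|^2\,(X_1n_1+X_2n_2)\to\int_0^\infty\eta'A,
\end{equation}
where $X_an_a=\langle X_a,\nabla n_a\rangle$.

Here we use that there are only two fields. At a given point, rotate $(X_1,X_2)$ by a constant rotation so that $n_2=0$ at that point. There $n_1\nabla n_1+n_3\nabla n_3=0$, which gives $|\nabla n_1|\leq n_3|\nabla n|$. Therefore $|X_1n_1+X_2n_2|\leq(1+\kappa/F)|\nabla n|$, and
$$
|f|^2\,|X_1n_1+X_2n_2|\leq(w+2\kappa)^{3/2}\,F^{1/2}|\nabla n| .
$$
Combining this with (\ref{second}), (\ref{first}) and the Cauchy-Schwarz inequality,
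\begin{equation}\label{logconvex}
\int_0^\infty\eta''A\geq0,\qquad\Big(\int_0^\infty\eta'A\Big)^2\leq\int_0^\infty\eta''A\cdot\int_0^\infty\eta A .
\end{equation}

\textbf{Step 3): contradiction.} Let $\eta$ be a probability density supported in $(0,\sigma)$, $\sigma<1$, and put $A_\sigma(t)=\int\eta(s-t)A(s)\,ds$ for $t\geq0$. By (\ref{logconvex}), $A_\sigma+\epsilon$ is log-convex for every $\epsilon>0$. Since $A_\sigma(0)\leq4\pi\sigma^2$ and $A_\sigma(3)\leq64\pi$, we get $A_\sigma\leq C\sigma^{2/3}$ on $[1,2]$. Letting $\sigma\to0$ contradicts (\ref{nonzero}).
\end{proof}

\section{Harmonic coordinates modulo negligible volume}\label{coordinates}

By a \emph{class} we mean either the $k$-patches for a fixed $k$, or the charts. A class is \emph{exhaustive} if the conclusion of Theorem \ref{atlas} holds for it. The class of $0$-patches is exhaustive, since we may take $\phi\equiv1$. The first lemma reduces exhaustiveness to a local statement.

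\begin{lem}\label{exhaust}
Suppose that a class has the following property for some $c_1=c_1(K)>0$. For every $\varepsilon>0$ and $r\leq r(K,\varepsilon)$ there is $L(K,\varepsilon,r)$ such that, for all $p$ outside a set of volume $\varepsilon$, some member of size $L$ has a core meeting $\cB(p,r)$ in volume at least $c_1r^3$. Then the class is exhaustive.
\end{lem}
\begin{proof}
Fix $\varepsilon$. Suppose we have at most $L$ members $(\phi_l,f_l)$ of size $L$, and let $\phi=\max\phi_l$; for the empty family $\phi=0$. Assume that the uncovered volume $|\{\phi<1\}|$ exceeds $\varepsilon$. We will lower it by $c\varepsilon$, with a new $L$ depending only on $K$, $\varepsilon$ and the old $L$. After at most $K/(c\varepsilon)$ such rounds the lemma is proved.

Let $E=\{\phi\leq\frac12\}$. If $|E|\leq\varepsilon/2$, it suffices to replace each $\phi_l$ by $\min\{1,2\phi_l\}$. So assume $|E|>\varepsilon/2$. By (\ref{poincare}),
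$$
\int_E|\cB(p,r)\cap\{\phi=1\}|\,dp\leq CL^2r^5 .
$$
Take $r=r(K,\varepsilon,L)$ small and apply the hypothesis with $\varepsilon/8$. We find $E^*\subset E$ with $|E^*|\geq\varepsilon/4$ such that each $p\in E^*$ has a member as in the hypothesis, and $|\cB(p,r)\cap\{\phi=1\}|\leq c_1r^3/4$.

We add such members one at a time. Let $U$ be the part of $\{\phi<1\}$ covered by the cores added so far. If $|U|\leq c\varepsilon$ with $c$ small, then (\ref{fubini}) gives a point $p\in E^*$ with $|\cB(p,r)\cap U|\leq c_1r^3/4$. Adding its member increases $|U|$ by at least $c_1r^3/2$. So $|U|>c\varepsilon$ after at most $Cr^{-3}$ additions.
\end{proof}

\begin{lem}\label{good}
Suppose that the $k$-patches are exhaustive. For every $\varepsilon>0$ there is $L=L(K,\varepsilon)$ such that, for each $r>0$, every $p$ outside a set of volume $\varepsilon$ lies in the core of a $k$-patch $(\phi,f)$ of size $L$ with
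\begin{gather}
\int_{\cB(p,r)\cap\supp\phi}\big(|\nabla\phi|^2+|\nabla^2f|^2\big)\leq Lr^3,\label{good1}\\
\int_{\cB(p,r)}\big(|\phi-1|^2+|\phi Q_f-Q_f(p)|^2\big)\leq Lr^5.\label{good2}
\end{gather}
\end{lem}
\begin{proof}
Cover $M$ up to volume $\varepsilon/2$. For each patch, apply (\ref{fubini}) to the integrand of (\ref{good1}), and (\ref{poincare}) to $\phi$ and $\phi Q_f$. Then use Chebyshev's inequality.
\end{proof}

\begin{prop}\label{rank}
If $k\leq2$ and the $k$-patches are exhaustive, then so are the $(k+1)$-patches.
\end{prop}
\begin{proof}
We verify the hypothesis of Lemma \ref{exhaust}. Take $p$ and $(\phi,f)$ as in Lemma \ref{good}. Let $e_1,\dots,e_k$ be obtained from $\nabla f^1,\dots,\nabla f^k$ by the Gram-Schmidt process. Put $X_a=\min\{1,4\phi\}e_a$ for $a\leq k$, and $X_a=0$ for $k<a\leq2$. By (\ref{good1}), $\int_{\cB(p,r)}|\nabla X_a|^2\leq C(L)r^3$.

Let $G=G_p$, let $\delta$ be as in Lemma \ref{transversal}, and rescale by $\rho=\delta r/2$, keeping the $e_a$ of unit length. For small $r$, the estimates (\ref{G1})--(\ref{G3}) hold for $s\geq\delta/4$, and $W\subset\cB(p,r)$. In the rescaled metric, (\ref{good1}) and (\ref{good2}) give
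$$
\int_W|\nabla X_a|^2+|W\cap\{\phi<\tfrac12\}|\leq C(L)r^2 .
$$
So $\int_Wq\geq\delta$ for small $r$. Moreover $q\leq|\nabla G|^2$ and $|W|+\int_W|\nabla G|^3\leq C$. Hence there is $c=c(K)>0$ such that, for small $r$, the set
$$
W\cap\{q\geq c\}\cap\{|\nabla G|\leq1/c\}\cap\{\phi\geq\tfrac12\}
$$
has volume at least $c$. The function
$$
\phi'=\beta(2\phi)\,\beta\Big(\frac G\delta\Big)\,\beta\Big(\frac1{\delta G}\Big)\,\beta\Big(\frac qc\Big)\,\beta\Big(\frac1{c|\nabla G|}\Big)
$$
equals $1$ on this set. On $\supp\phi'$ we have $\phi\geq\frac14$, so there $q$ is the squared distance from $\nabla G$ to the span of the $\nabla f^a$. Also $q\geq c/2$ there, and $G$ and $|\nabla G|$ are bounded. So the Gram matrix of $(f,G)$ is bounded from above and below on $\supp\phi'$. By (\ref{G3}), the $L^2$ norms of $\nabla^2G$ and $\nabla\phi'$ on $\supp\phi'$ are bounded. Scaling back, $(\phi',(f,G_p))$ is a $(k+1)$-patch of size $L(K,\varepsilon,r)$ whose core meets $\cB(p,r)$ in volume at least $c\rho^3$.
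\end{proof}

\begin{prop}\label{injective}
If the $3$-patches are exhaustive, then so are the charts.
\end{prop}
\begin{proof}
Let $S$ be the best constant in $\int F^6\leq S(\int|\nabla F|^2)^3$ on $\RR^3$. Truncating and dilating an extremal function, we fix a smooth nonincreasing $\psi:[0,\infty)\to[0,1]$, constant near $0$ and zero on $[1,\infty)$, for which $\psi_0(y)=\psi(|y|)$ satisfies
\begin{equation}\label{bubble}
S\Big(\int_{\RR^3}|\nabla\psi_0|^2\Big)^3\leq\frac{10}9I_0,\qquad I_0:=\int_{\RR^3}\psi_0^6>0.
\end{equation}

Take $p$ and a $3$-patch $(\phi,f)$ as in Lemma \ref{good}. Put $u=Q_f(p)^{-1/2}f$, so that $Q_u(p)=I$. For a small universal $\tau>0$ let
$$
\zeta=\beta(2\phi)\,\beta\big(\tau/|Q_u-I|\big).
$$
Rescale by $\rho=r/2$ and replace $u$ by $u/\rho$. For small $r$ we have $\{G>1\}\subset\cB(p,r)$, and by (\ref{good1}) and (\ref{good2}),
$$
\int_{\{G>1\}}|\nabla\zeta|^2+|\{G>1\}\cap\{\zeta<1\}|\leq\Psi(r|L).
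$$
By the flux identity in (\ref{G1}), $\psi(1/G)$ has the same Dirichlet energy as $\psi_0$. By the lower bound in (\ref{G2}), $\int\psi(1/G)^6\geq I_0$. So $\varphi=\zeta\,\psi(1/G)$ satisfies
\begin{equation}\label{almost}
\|\nabla\varphi\|_2\leq\|\nabla\psi_0\|_2+\Psi(r|L),\qquad\int\varphi^6\geq I_0-\Psi(r|L).
\end{equation}

On the compact set $\supp\varphi$ we have $|Q_u-I|\leq2\tau$, so $u$ is a local diffeomorphism near it. For $y\in\RR^3$, let $\varphi_1(y)\geq\varphi_2(y)\geq\cdots$ be the values of $\varphi$ on the finite set $u^{-1}(y)\cap\supp\varphi$, followed by zeros. Locally, this is the decreasing rearrangement of finitely many functions $\varphi\circ\sigma_j$, where the $\sigma_j$ are local inverses of $u$. Therefore
$$
F=\Big(\sum_j\varphi_j^2\Big)^{1/2},\qquad\theta=\varphi_1-\varphi_2
$$
are Lipschitz with compact support, and both $|\nabla F|^2$ and $\frac14|\nabla\theta|^2$ are at most $\sum_j|\nabla(\varphi\circ\sigma_j)|^2$. For small $\tau$ and $r$, the area formula, (\ref{bubble}) and (\ref{almost}) give
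$$
\int_{\RR^3}F^6\leq\frac54I_0,\qquad\int_{\RR^3}\sum_j\varphi_j^6\geq\frac34I_0 .
$$
Now $\sum_j\varphi_j^6\leq\varphi_1^4F^2$. If $F^4\geq2\varphi_1^4$, this is at most $\frac12F^6$. Otherwise $\varphi_2\leq\frac23\varphi_1$, and it is at most $\sqrt2(3\theta)^6$. Consequently
$$
\sqrt2\,3^6\int_{\RR^3}\theta^6\geq\frac34I_0-\frac58I_0=\frac18I_0.
$$
Since $\theta\leq1$ and $|\{\theta>0\}|\leq C$ by (\ref{G2}), we get $|\{\theta\geq c\}|\geq c$ for some $c=c(K)>0$.

Define $\phi'=\min\{1,c^{-1}(\varphi-\varphi_2\circ u)_+\}$, extended by zero outside $\supp\varphi$. A point where $\phi'>0$ is the unique maximum point of $\varphi$ on its fiber. So $u$ is injective on $\{\phi'>0\}$, and there $\phi'=\min\{1,c^{-1}\theta\circ u\}$. Thus $\int|\nabla\phi'|^2\leq C$ and $|\{\phi'=1\}|\geq c/2$. The support of $\phi'$ is a disjoint union of two compact sets, on which $u$ respectively preserves and reverses the orientation. We keep the one containing at least half of the core, and reflect $u$ if necessary. Scaling back, we obtain a chart as required in Lemma \ref{exhaust}.
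\end{proof}

\begin{proof}[Proof of Theorem \ref{atlas}]
Apply Proposition \ref{rank} with $k=0,1,2$, and then Proposition \ref{injective}.
\end{proof}

\section{Convergence outside a set of small boundary area}\label{convergence}

We begin with a Lusin type lemma for a single chart.

\begin{lem}\label{holder}
Let $(\phi,u)$ be a chart of size $L$, and let $\varepsilon>0$. There is a Lipschitz function $e\geq0$ on $M$ with $\int|\nabla e|+|\{e>0\}|\leq\varepsilon$ such that, for all $x,x'\in\{e<1\}\cap\{\phi\geq\frac12\}$,
\begin{equation}\label{holder-est}
|\phi(x)-\phi(x')|+|Q_u(x)-Q_u(x')|\leq C(L,\varepsilon)\,|u(x)-u(x')|^{1/5}.
\end{equation}
\end{lem}
\begin{proof}
Let $h=(\phi,\phi Q_u)\circ u^{-1}$ on $u(\{\phi>0\})$, extended by zero. It is a Lipschitz function on $\RR^3$, bounded by $C(L)$ in $L^\infty$ and in $W^{1,2}$. Its mollification $h^t$ at scale $t$ satisfies $\|h-h^t\|_2\leq C(L)t$ and $|\nabla h^t|\leq C(L)/t$. So $b_t=\phi\cdot(|h-h^t|\circ u)$ satisfies $\|b_t\|_2\leq C(L)t$ and $\|\nabla b_t\|_2\leq C(L)$ on $M$. For $e_t=(2t^{-1/4}b_t-1)_+$ it follows that
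$$
|\{e_t>0\}|\leq C(L)t^{3/2},\qquad\int|\nabla e_t|\leq C(L)t^{1/2}.
$$
Let $e$ be the sum of the $e_t$ over dyadic $t\leq t_0(L,\varepsilon)$. The sum is finite, because $h$ is Lipschitz. For $x,x'$ as in the statement and all such $t$,
$$
|h(u(x))-h(u(x'))|\leq4t^{1/4}+C(L)t^{-1}|u(x)-u(x')| .
$$
Take $t$ comparable to $\min\{t_0,|u(x)-u(x')|^{4/5}\}$.
\end{proof}

Next we enlarge the deleted set so that what remains is noncollapsed.

\begin{lem}\label{hull}
There is $c_0=c_0(K)>0$ with the following property. Let $e\geq0$ be Lipschitz with $\int|\nabla e|+|\{e>0\}|\leq\varepsilon\leq c_0$. Then there is a smooth open set $Z\supset\{e\geq1\}$ with $\Area(\partial Z)+|Z|\leq10\varepsilon$, such that $N=M\setminus Z$ is connected and
\begin{equation}\label{lower}
|\hat B(x,t)|\geq c_0t^3\quad\text{for }x\in N,\ t\leq c_0.
\end{equation}
\end{lem}
\begin{proof}
Smoothing $e$ and using the co-area formula, we find a smooth open set $Z'$ with $\{e\geq1\}\subset Z'\subset\{e>0\}$ and $P(Z')\leq4\varepsilon$. Let $Z$ minimize the perimeter among sets which contain $Z'$ and have volume at most $\frac12|M|$. Then $P(Z)\leq4\varepsilon$, and $|Z|\leq\varepsilon$ by (N2) if $c_0$ is small. The boundary of $Z$ is $C^{1,1}$ \cite[Theorem 1.3]{HI01}.

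Let $E\subset N$ with $|E|\leq\frac12|N|$, and let $P_N(E)$ be its perimeter in the interior of $N$. If $|E|\leq\frac14|M|$, the inequality $P(Z)\leq P(Z\cup E)$ gives $P(E)\leq2P_N(E)$. If $|E|>\frac14|M|$, the same holds because $P(E)\geq8\varepsilon$ by (N2). Hence
$$
|E|^{2/3}\leq2KP_N(E).
$$
A diffeomorphism which is $C^1$-close to the identity carries $Z$ onto a slightly larger smooth domain, and the inequality persists with $4K$. It shows that $N$ is connected. Applied to $E=\hat B(x,t)$ and integrated in $t$, it gives (\ref{lower}).
\end{proof}

To compare distances we move segments off a surface of small area. This idea is used in \cite[Sections 2 and 5]{Don24}.

\begin{lem}\label{segments}
For $\eta\in(0,\frac1{100}]$ there is $\eta'=\eta'(K,\eta)>0$ with the following property. Let $N$ be as in Lemma \ref{hull} and $10t\leq c_0$. Let $u:\hat B(x,10t)\to\RR^3$ be smooth and injective, with
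\begin{equation}\label{distortion}
(1-\eta)|\xi|\leq|du(\xi)|\leq(1+\eta)|\xi|\quad\text{for all }\xi.
\end{equation}
If $\Area(\partial N\cap\hat B(x,10t))\leq\eta't^2$, then
$$
\big||u(z)-u(z')|-\hat d(z,z')\big|\leq C\eta t\ \text{ on }\hat B(x,t),\qquad |u(\hat B(x,t))\,\triangle\,B(u(x),t)|\leq C\eta t^3 .
$$
\end{lem}
\begin{proof}
Assume $u(x)=0$. The map $u$ is $(1+\eta)$-Lipschitz on $\hat B(x,5t)$, which gives one half of each estimate. Let $\Sigma=u(\partial N\cap\hat B(x,10t))$. A segment of length at most $5t$ which starts in $u(\hat B(x,2t))$ and misses $\Sigma$ lifts to a path in $\hat B(x,10t)$. For fixed $v$, the set of $y$ such that $[y,y+v]$ meets $\Sigma$ has volume at most $|v|\Area(\Sigma)$. So the pairs $(y,y')\in B(0,3t)^2$ whose segment meets $\Sigma$ have measure at most $C\eta't^6$.

For $z\in\hat B(x,t)$, the set $V_z=u(\hat B(z,\eta t))$ has volume at least $c\eta^3t^3$ by (\ref{lower}). If $\eta'$ is small, some segment from $V_z$ to $V_{z'}$ misses $\Sigma$. Since $u$ is injective, its lift joins $\hat B(z,\eta t)$ to $\hat B(z',\eta t)$. So $\hat d(z,z')\leq|u(z)-u(z')|+C\eta t$.

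Similarly, if a point of $B(0,(1-4\eta)t)$ is not in $u(\hat B(x,t))$, then every segment from $V_x$ to it meets $\Sigma$. Such points have volume at most $C\eta'\eta^{-3}t^3$, which is at most $\eta t^3$ for small $\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\varepsilon\leq c_0$. Apply Theorem \ref{atlas} with the values $1,\frac12,\frac13,\dots$ and list the resulting charts of $M_i$ as $(\phi_i^l,u_i^l)$, $l\geq1$. After inserting empty charts, the size $L_l$ is independent of $i$, and the volume not covered by the first $n$ cores tends to zero as $n\to\infty$, uniformly in $i$.

Apply Lemma \ref{holder} to the $l$-th chart with $2^{-l}\varepsilon/10$, and apply Lemma \ref{hull} to the sum of the resulting functions over $l\leq i$. This defines $Z_i$ and $N_i=M_i\setminus Z_i$, with $\Area(\partial Z_i)+|Z_i|\leq\varepsilon$.

By (\ref{lower}) and (N1), the length spaces $N_i$ are precompact in the Gromov-Hausdorff topology. Pass to a subsequence and embed them in one compact metric space, where they converge to a compact geodesic space $X$. We may assume that the volume measures converge to $\mathfrak m$, the area measures of $\partial N_i$ converge to $\mu$, the currents converge to $T$ as in Theorem \ref{SW}, and the sets $N_i\cap\{\phi_i^l=1\}$ converge to closed sets $X_l$, possibly empty. Then
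\begin{equation}\label{limit}
\mathfrak m(B(x,t))\geq c_0t^3\ \text{ for }x\in X,\ t\leq c_0,\qquad \mathfrak m\Big(X\setminus\bigcup_lX_l\Big)=0 .
\end{equation}

\textbf{Step 1): local coordinates.} Let $x\in X_l$, and take $x_i\in N_i\cap\{\phi_i^l=1\}$ converging to $x$. By (\ref{holder-est}), a path in $N_i$ from $x_i$ must have a definite length, independent of $i\geq l$, before it reaches $\{\phi_i^l=\frac12\}$. Using (\ref{holder-est}) again, for each $\eta$ there is $\rho=\rho(l,\eta)>0$ such that
$$
u_i=Q_{u_i^l}(x_i)^{-1/2}\big(u_i^l-u_i^l(x_i)\big)
$$
is injective, preserves the orientation, and satisfies (\ref{distortion}) on $\hat B(x_i,4\rho)$. Along a further subsequence, $u_i$ converges to a map $u:B(x,\rho)\to\RR^3$. Taking $\eta=\frac1{100}$, we see that there is $\rho_l>0$ with
\begin{equation}\label{upper}
\mathfrak m(B(x,t))\leq5t^3\quad\text{for }x\in X_l,\ t\leq5\rho_l .
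\end{equation}

\textbf{Step 2): tangent cones and rectifiability.} Let
$$
X_{l,j}=\{x\in X_l:\ \mu(B(x,t))\leq jt^3\text{ for all }t\leq\rho_l\}.
$$
By (\ref{upper}) and the $5r$-covering lemma, $\mathfrak m(X_l\setminus X_{l,j})\leq C\mu(X)/j$. So the sets $X_{l,j}$ cover $\mathfrak m$-almost all of $X$.

Fix $x\in X_{l,j}$ and $\eta$, and take $u_i$ and $u$ from Step 1. Let $z\in X_{l,j}\cap B(x,\rho/2)$ and $z_i\to z$. If $t$ is small, depending on $l$, $j$ and $\eta$ but not on $z$, then $\mu(B(z,11t))<\eta't^2$. So Lemma \ref{segments} applies to $\hat B(z_i,10t)$ for large $i$. In the limit, $u$ changes distances in $B(z,t)$ by at most $C\eta t$, its image is $C\eta^{1/3}t$-dense in $B(u(z),t)$, and
$$
\big|\mathfrak m(B(z,t))-\tfrac{4\pi}3t^3\big|\leq C\eta t^3 .
$$
Take $z=x$ and let $\eta\to0$. We find that $(X,t^{-1}d,x)$ converges to $(\RR^3,g_E,0)$ as $t\to0$, and that
\begin{equation}\label{density}
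\lim_{t\to0}\frac{\mathfrak m(B(x,t))}{\frac{4\pi}3t^3}=1 .
\end{equation}
Next fix a small $\eta$, and take $t=2d(z,z')$ for $z,z'\in X_{l,j}$ near $x$. This shows that $u$ is bi-Lipschitz on a neighborhood of $x$ in $X_{l,j}$.

By (\ref{limit}) we have $\cH^3\leq C\mathfrak m$, and by (\ref{density}) we have $\mathfrak m\ll\cH^3$. So $X$ is countably $\cH^3$-rectifiable, and its tangent cone is $\RR^3$ at $\cH^3$-almost every point. By (\ref{density}), $\mathfrak m$ is asymptotically doubling almost everywhere, so we may differentiate $\cH^3$ with respect to $\mathfrak m$ along balls. Theorem \ref{kirchheim} and (\ref{density}) then give $\mathfrak m=\cH^3$.

\textbf{Step 3): intrinsic flat convergence.} Lower semicontinuity of mass gives $\|T\|\leq\mathfrak m$. Let $x\in X_l$, and take $\eta$, $\rho$ and $u_i$ as in Step 1. Extend the components $u_{i,a}$ of $u_i$ from $\hat B(x_i,2\rho)$ to $(1+\eta)$-Lipschitz functions on the ambient space. Along a subsequence they converge uniformly to functions $v_a$. Let $\psi\geq0$ be Lipschitz and supported in the ambient ball $B(x,\rho)$. Since the masses and boundary masses are bounded, \cite[Proposition 5.1]{AK00} gives
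$$
T(\psi\,dv_1\wedge dv_2\wedge dv_3)=\lim_{i\to\infty}\int_{N_i}\psi\,du_{i,1}\wedge du_{i,2}\wedge du_{i,3}\geq(1-\eta)^3\int\psi\,d\mathfrak m .
$$
The inequality holds because $u_i$ preserves the orientation. Hence $\|T\|\geq(1-C\eta)\mathfrak m$ on $B(x,\rho)$. For each $\eta$, these balls cover $\mathfrak m$-almost all of $X$. So $\|T\|=\mathfrak m$.

By (\ref{limit}), $\mathrm{set}(T)=X$. The mass of $T$ is $\mathfrak m(X)=\lim|N_i|$. By Theorem \ref{SW}, $N_i$ converges to $(X,d,T)$ in the volume preserving intrinsic flat sense.
\end{proof}

\end{document}
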